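\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times,amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\dee}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
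\renewcommand{\mod}[1]{\,(\mathrm{mod}\,#1)}

\begin{document}

\title[Pair correlation and the Delta function]{Pair correlation of sums of powers and the Erd\H os--Hooley Delta function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11D75; Secondary: 11N37, 11P21, 11L15}
\keywords{Erd\H os--Hooley Delta function, pair correlation, Berry--Tabor conjecture, Diophantine inequalities}

\begin{abstract}
Let $3\le k\le\ell$ be integers with $1/k+1/\ell\ge1/2$. We prove that the values of $x^2+\alpha y^k+\beta z^\ell$ have Poisson pair correlation when $\alpha$, $\beta$ and $\alpha/\beta$ are positive irrational algebraic numbers. We also prove an asymptotic formula for inequalities in two squares and four biquadrates. Both problems lie at the square-root barrier, where Hooley's method yields only an upper bound, too large by the mean value of the Erd\H os--Hooley Delta function. Our proofs rely on the Koukoulopoulos--Tao bound for this mean value, and on the size of its exponent.
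\end{abstract}

\maketitle

\section{Introduction}

The \emph{Erd\H os--Hooley Delta function}
\[
\Delta(n)\coloneqq\sup_{u\in\R}\#\{d|n: e^u<d\le e^{u+1}\}
\]
measures how strongly the divisors of $n$ cluster. After work of Hooley \cite{hooley} and of Hall and Tenenbaum \cite{HT}, Koukoulopoulos and Tao \cite{KT} obtained the bound
\begin{equation}\label{eq:KT}
\sum_{n\le x}\Delta(n)\ll x(\log\log x)^{11/4}.
\end{equation}
La Bret\`eche and Tenenbaum \cite{BT-note} lowered the exponent to $5/2$. By a theorem of Ford, Koukoulopoulos and Tao \cite{FKT}, it cannot be lowered to $1.35$.

One of the main reasons for studying $\Delta$ is its use in additive problems. Suppose that we wish to count coincidences among numbers of the form $x^2+b\le X$, where $b$ is a sum of higher powers. A coincidence $x_1^2+b_1=x_2^2+b_2$ exhibits a divisor $x_1+x_2$ of $b_2-b_1$ of size about $X^{1/2}$. Hooley's method is to bound the number of such divisors using $\Delta(b_2-b_1)$; see \cite{hooley,tenenbaum,robert,BT-powers} and \cite[Remark 2]{KT}. This costs a factor equal to the mean value of $\Delta$, which is unbounded. Hence no improvement of \eqref{eq:KT} can by itself give the correct order of magnitude, much less an asymptotic formula.

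In this paper we obtain asymptotic formulas in such problems when the higher powers have irrational coefficients. Call $\mu\in\R$ \emph{Diophantine} if $\|q\mu\|\gg_\eps q^{-1-\eps}$ for all $q\in\N$ and $\eps>0$, where $\|\cdot\|$ is the distance to the nearest integer. Real algebraic irrationals are Diophantine by Roth's theorem. Throughout, $k$ and $\ell$ are integers such that
\begin{equation}\label{eq:exponents}
3\le k\le\ell\qquad\text{and}\qquad \sigma\coloneqq\frac12+\frac1k+\frac1\ell\ge1 .
\end{equation}
Thus $(k,\ell)$ is one of $(3,3)$, $(3,4)$, $(3,5)$, $(3,6)$ and $(4,4)$.

Given $\alpha,\beta>0$, list the numbers $x^2+\alpha y^k+\beta z^\ell$ with $(x,y,z)\in\N^3$ as $E_1\le E_2\le\cdots$, with multiplicity. The number of them up to $E$ is asymptotic to $\kappa E^\sigma$, where $\kappa$ is the volume of the region $x^2+\alpha y^k+\beta z^\ell\le1$ in the positive octant. The condition $\sigma\ge1$ thus says that their mean spacing is bounded. The numbers $\lambda_i\coloneqq\kappa E_i^\sigma$ have mean spacing $1$.

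\begin{theorem}[Poisson pair correlation]\label{thm:pair}
Assume \eqref{eq:exponents} and let $\alpha,\beta>0$ be Diophantine. If $k=\ell$, assume also that $\alpha/\beta$ is irrational. Then, for every bounded interval $I\subset\R$,
\[
\lim_{N\to\infty}\frac1N\#\{(i,j): i\ne j,\ \lambda_i\le N,\ \lambda_j-\lambda_i\in I\}=|I| .
\]
\end{theorem}

For instance, the theorem applies to $x^2+\sqrt2\,y^4+\sqrt3\,z^4$. The same method treats a sum of two squares in place of a difference.

\begin{theorem}[Two squares and four biquadrates]\label{thm:gaps}
Fix Diophantine numbers $\theta_1,\dots,\theta_4>0$ and a number $h>0$. As the real number $N$ tends to infinity, the number of $(x_1,x_2)\in\Z^2$ and $\by\in\N^4$ with
\[
N\le x_1^2+x_2^2+\theta_1y_1^4+\theta_2y_2^4+\theta_3y_3^4+\theta_4y_4^4\le N+h
\]
is asymptotic to $\pi\,\Gamma(5/4)^4(\theta_1\theta_2\theta_3\theta_4)^{-1/4}hN$. In particular, the gaps between consecutive values of this polynomial tend to zero.
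\end{theorem}

\begin{rem}
The numbers $E_i$ are the energy levels of a separable system with three degrees of freedom, and Theorem \ref{thm:pair} confirms the prediction of Berry and Tabor \cite{berry} for their pair correlation. Results of this type for almost all polynomials in a family are due to Sarnak \cite{sarnak} and VanderKam \cite{vanderkam}. For individual quadratic polynomials, they were proved by Eskin, Margulis and Mozes \cite{EMM} and by Marklof \cite{marklof}, using unipotent dynamics. We know of no earlier proof of Theorem \ref{thm:pair} or Theorem \ref{thm:gaps} for any specific choice of coefficients.
\end{rem}

\begin{rem}
The reciprocals of the six exponents in Theorem \ref{thm:gaps} add up to $2$. Thus even square-root cancellation in every exponential sum would only bound the minor arcs by a multiple of the main term. See \cite{FW} for a discussion of this barrier in Waring's problem. Theorem \ref{thm:pair} lies at the same barrier. When $\sigma=1$, it implies by the Cauchy--Schwarz inequality that the integers $x^2+\lfloor\alpha y^k+\beta z^\ell\rfloor$ have positive lower density.
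\end{rem}

\begin{rem}
Our argument needs the exponent in \eqref{eq:KT} to be less than $4$ for Theorem \ref{thm:pair}, and less than $3$ for Theorem \ref{thm:gaps}. The bounds known before \cite{KT} would not suffice. We do not improve \eqref{eq:KT} itself. We also do not treat rational coefficients, for which the proof of Lemma \ref{lem:dilation} breaks down.
\end{rem}

\section{Notation}

The symbols $O$, $\ll$ and $\asymp$ have their usual meanings. Implied constants may depend on the coefficients of our polynomials and on fixed test functions. The letter $p$ always denotes a prime, and $c$ denotes a small positive constant that may change from line to line. We put $e(t)\coloneqq e^{2\pi it}$ and $\widehat K(t)\coloneqq\int K(s)e(-st)\dee s$. Arithmetic functions are extended to negative integers as even functions, and $\tau$ is the divisor function.

The parameter $X$ is always large. We write $L\coloneqq\log X$, $L_2\coloneqq\log L$, $L_3\coloneqq\log L_2$, and
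\[
P_j\coloneqq X^{1/j},\qquad \delta\coloneqq\frac{X^{1/2}}{P_kP_\ell}=X^{1-\sigma},\qquad Z\coloneqq L^{1/10^5},\qquad M\coloneqq\exp(L^{1/2}).
\]
We also put $v\coloneqq\exp(L^{0.99})$ and $\Lambda\coloneqq L_2/100$, so that $\sum_{v\le p<X}1/p=\Lambda+o(1)$. Let $\Omega^*(n)$ count the prime factors $p\ge v$ of $n$, with multiplicity. We say that $n$ is \emph{rich} if $\Omega^*(n)\ge3\Lambda/2$, and \emph{poor} if $\Omega^*(n)\le3\Lambda/4$.

As in \cite{KT}, the sets $\CS_{<x}$ and $\CS_{[y,x)}$ consist of the square-free integers composed of primes in $[2,x)$ and in $[y,x)$, respectively. A \emph{random element} of such a set takes the value $n$ with probability proportional to $1/n$.

A \emph{kernel} is a non-negative Schwartz function whose Fourier transform has compact support. The indicator of a bounded interval lies between two differences of kernels whose integrals are arbitrarily close. Indeed, for the interval $[-1,1]$, let $K$ be the convolution of its indicator with a highly concentrated kernel of integral $1$. Then take the majorant $(1+\eps)K(s/(1+\eps))$ and the minorant $(1-s^{2r})K(s)$, with $\eps$ small and $r$ large.

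\section{Methods of proof}\label{sec:methods}

Fix Diophantine numbers $\mu_1,\dots,\mu_4$ and a kernel $K$. Let $(k_1,k_2,k_3,k_4)\coloneqq(k,k,\ell,\ell)$ and
\[
F(\by)\coloneqq N+\sum_{i=1}^4\mu_iy_i^{k_i},\qquad\text{where}\quad N=O(X).
\]
A \emph{box} $\CI$ is the set of integer points in a product of intervals $I_i\subseteq(0,P_{k_i}]$. All our estimates are uniform in $N$ and $\CI$. We attach to these data the quantities
\[
\nu(m)\coloneqq\frac1{\delta(P_kP_\ell)^2}\sum_{\by\in\CI}K\Big(\frac{F(\by)-m}{\delta}\Big)\quad(m\in\Z),
\qquad V\coloneqq\frac{\widehat K(0)\,\#\CI}{(P_kP_\ell)^2}\ll1 .
\]
Terms with $|F(\by)-m|>X^{1/2}$ are negligible by the rapid decay of $K$, and we discard them without comment when convenient. Both theorems reduce to counting divisors of $m$ of size up to $X^{1/2}$ with the weight $\nu(m)$.

Put $f_i(t)\coloneqq P_{k_i}^{-1}\sum_{y\in I_i}e(\mu_ity^{k_i})$. Poisson summation gives
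\begin{equation}\label{eq:poisson}
\sum_{m\equiv b\mod d}\nu(m)=\frac Vd+\frac1d\sum_{a\ne0}\widehat K\Big(\frac{\delta a}d\Big)e\Big(\frac{a(N-b)}d\Big)\prod_{i=1}^4f_i\Big(\frac ad\Big).
\end{equation}
Only $|a/d|\le T$ contribute, where $T\coloneqq C/\delta$ for a constant $C\ge1$ depending on $K$.

Our key estimate, Proposition \ref{prop:key}, shows that the terms with $a\ne0$ are small when summed over any set of slightly fewer than $X^{1/2}$ moduli. To see why, write $y=py'$. If $f_i$ is large at $t$, then a shorter Weyl sum is large at many of the points $p^kt$. One family of large values thus produces many such families, while \eqref{eq:KT} limits their total mass. The variables with no prime factor of a usable size have density about $1/L_2$. They contribute about $L_2^{11/4-4}$, and this is where the exponent matters.

It remains to pass from divisors near $X^{1/2}/Z$ to divisors near $X^{1/2}$. The poor integers are sparse, so Proposition \ref{prop:key} lets us discard all factorizations $m=dd'$ in which either factor is poor. What remains comes from rich integers $m$. In Proposition \ref{prop:smooth} we show that, on average over rich $m$, the number of divisors in a window hardly changes when the window is moved. This step needs only the distribution of $\nu$ to small moduli.

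Several ingredients are adapted from earlier work. The separate treatment of divisors near the square root goes back to Hooley \cite{hooley57}. Lemma \ref{lem:transfer} follows Erd\H os \cite{erdos} and Shiu \cite{shiu}. Lemma \ref{lem:large} uses the moment recursion of \cite{MT,KT}, and oscillating versions of $\Delta$ are studied in \cite{BT-osc}. Lemma \ref{lem:prune} is a variant of Br\"udern's pruning lemma \cite{brudern}. Lemma \ref{lem:dilation} uses Ramar\'e's identity in the manner of \cite{MR}. Lemma \ref{lem:sparse} rests on the efficient differencing of Vaughan \cite{vaughan} and Wooley \cite{wooley}.

\section{Basic estimates}

We begin by quoting a weak form of the results in \cite{hooley96,SW}.

\begin{lemma}[Equal sums of two powers]\label{lem:paucity}
Fix $j\ge3$. The equation $y_1^j+y_2^j=y_3^j+y_4^j$ has $O(Y^{13/7})$ solutions in integers $1\le y_i\le Y$ with $\{y_1,y_2\}\ne\{y_3,y_4\}$. In particular, it has $O(Y^2)$ solutions in all.
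\end{lemma}

By Fourier inversion, H\"older's inequality and the periodicity of the $f_i$, this implies that
\begin{equation}\label{eq:nu0}
\nu(0)\ll\int_{-T}^T\prod_{i=1}^4|f_i(t)|\dee t\ll\frac T{P_kP_\ell}\ll X^{-1/2}.
\end{equation}

\begin{lemma}[Small moduli]\label{lem:small}
For $1\le i\le4$, let $j_i\in\{k,\ell\}$, let $r_i\le M^2$ be a natural number, and let $I_i\subseteq(0,P_{j_i}]$ be an interval. Let $\CY$ be the set of $\by$ with $y_i\in I_i$ and $r_i|y_i$ for all $i$. If $1\le T'\le M^5/\delta$ and $d\le X^{1/100}$, then
\[
\sum_{\by\in\CY}\sum_{d|m}T'K\Big(T'\Big(N+\sum_{i}\mu_iy_i^{j_i}-m\Big)\Big)=\frac{\widehat K(0)\,\#\CY}d+O\Big(X^{-1/70}\prod_iP_{j_i}\Big).
\]
\end{lemma}

\begin{proof}
After Poisson summation, we must bound Weyl sums of degree $j=j_i$ and length at most $P_j$, with leading coefficient $\theta=\mu_iar_i^j/d$, where $0<|a|\ll dT'$. Take a reduced fraction $b/q$ with $q\le P_j^{j-1}$ and $|q\theta-b|\le P_j^{1-j}$. Then $\|qar_i^j\mu_i\|\le dP_j^{1-j}$. Since $\mu_i$ is Diophantine and $1/\delta\le X^{1/6}$, we deduce that
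\[
q\ge X^{2/3-1/6-1/50-o(1)}\ge P_j .
\]
By Weyl's inequality, the sum is at most $P_j^{1-2^{1-j}+o(1)}$. The non-zero frequencies therefore contribute at most $X^{o(1)}\delta^{-1}P_\ell^{-2^{3-\ell}}\prod_iP_{j_i}$. For the five pairs $(k,\ell)$, in the order listed after \eqref{eq:exponents}, the quantity $\delta^{-1}P_\ell^{-2^{3-\ell}}$ equals $X^{-1/6}$, $X^{-1/24}$, $X^{-1/60}$, $X^{-1/48}$ and $X^{-1/8}$.
\end{proof}

Put $\tau^*(n)\coloneqq\tau(n)2^{\Omega^*(n)}$, and note that $\tau^*(n)\le X^{o(1)}$ for $n\le X^2$. We call $H\colon\N\to[0,\infty)$ \emph{admissible} if $H(1)\ll1$ and $H(ab)\le H(a)\tau^*(b)$ whenever $(a,b)=1$. We write
\[
\langle H\rangle\coloneqq\frac1L\sum_{n\in\CS_{<X}}\frac{H(n)}n .
\]
The function $\Delta$ is admissible, and the logarithmic form \cite[Corollary 7.2]{KT} of \eqref{eq:KT} reads
\begin{equation}\label{eq:KTlog}
\langle\Delta\rangle\ll L_2^{11/4}.
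\end{equation}

\begin{lemma}[Transference]\label{lem:transfer}
Let $w\colon\Z\to[0,\infty)$ and $0\le W\ll1$ satisfy $\sum_{d|m}w(m)=W/d+O(X^{-1/100})$ for all $d\le X^{1/200}$. Then, for admissible $H$,
\[
\sum_{0<|m|\le X^2}w(m)H(m)\ll W\langle H\rangle+X^{-c}.
\]
\end{lemma}

\begin{proof}
Put $R\coloneqq X^{1/1000}$ and $S\coloneqq\sum_{a\le R}H(a)/a$. Splitting off the square-full part of $a$ shows that $S\ll L\langle H\rangle$. For $a\le R$ and $2\le z\le R$, the upper bound sieve shows that the multiples $m$ of $a$ for which $m/a$ has no prime factor below $z$ have total weight
\begin{equation}\label{eq:sieve}
\ll \frac W{a\log z}+R^2X^{-1/100+o(1)} .
\end{equation}
The second term will contribute $O(X^{-c})$ in all.

Arrange the prime powers exactly dividing $m$ in increasing order of the primes. Write $|m|=ab$, where $a$ is the longest initial product not exceeding $R$. Let $p$ be the least prime factor of $b$, with $p=\infty$ if $b=1$.

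If $p>R^{1/2}$, then $\tau^*(b)\ll1$, and \eqref{eq:sieve} gives the contribution $O(WS/L)$. If $p\le R^{1/2}$ and $a\le R^{1/2}$, then $m$ is divisible by a proper prime power in $(R^{1/2},R]$. If $p\le L^2$ and $a>R^{1/2}$, then $m$ is divisible by an $L^2$-smooth number in $(R^{1/2},R]$. The reciprocals of all these numbers sum to $O(R^{-1/5})$, so the last two cases contribute $O(X^{-c})$.

In the remaining case, $a>R^{1/2}$ and $\max\{L^2,R^{1/(j+1)}\}<p\le R^{1/j}$ for some $j\ge2$. Here $\tau^*(b)\le B^j$ for an absolute constant $B$. Let $A$ be a large constant and put $s\coloneqq2Aj/\log R=o(1)$. Then
\[
1\le e^{-Aj}a^s=e^{-Aj}\sum_{\substack{a=a_1a_2\\(a_1,a_2)=1}}\ \prod_{p_1^r\|a_2}(p_1^{rs}-1).
\]
The sum of $H(a)/a$ over the relevant $a$ is therefore at most
\[
e^{-Aj}S\prod_{p_1\le R^{1/j}}\Big(1+\sum_{r\ge1}\frac{\tau^*(p_1^r)(p_1^{rs}-1)}{p_1^r}\Big)\ll_Ae^{-Aj}S .
\]
By \eqref{eq:sieve}, this case contributes $\ll\sum_jjB^je^{-Aj}WS/L\ll WS/L$.
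\end{proof}

For $L^{-8}\le\eps\le1$, cut each interval $(0,P_{k_i}]$ into $\lceil1/\eps\rceil$ equal parts, and call the resulting boxes \emph{$\eps$-boxes}. On each of them, $F$ varies by $O(\eps X)$. Moreover, if $y_2,y_3,y_4$ are given, then $F(\by)=O(\eps X)$ for only $O(\eps^{1/k}P_k)$ values of $y_1$. As $k\le4$, we see that
\begin{equation}\label{eq:boxes}
\text{the $\eps$-boxes meeting $\{F=O(\eps X)\}$ contain $O\big(\eps^{1/4}(P_kP_\ell)^2\big)$ points in all.}
\end{equation}
Lemmas \ref{lem:small} and \ref{lem:transfer} now give, for admissible $H$ and $L^{-8}\le\eps\le1$,
\begin{equation}\label{eq:transfer}
\sum_{m\ne0}\nu(m)H(m)\ll V\langle H\rangle+X^{-c},\qquad
\sum_{0<|m|\le\eps X}\nu(m)H(m)\ll\eps^{1/4}\langle H\rangle+X^{-c}.
\end{equation}

\section{Control on oscillating divisor sums}

Let $\chi$ be a Dirichlet character modulo $4$, and let $\psi\in C_c^\infty(\R)$. We say that $(\psi,\chi)$ is \emph{oscillating} if $\chi$ is non-principal or $\int\psi=0$. Define
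\[
\Delta_{\psi,\chi}(n;u)\coloneqq\sum_{d|n}\chi(d)\psi(\log d-u),\qquad
\Delta^*_{\psi,\chi}(n)\coloneqq(j+1)\sup_{u\in\R}|\Delta_{\psi,\chi}(n;u)|\quad\text{when }2^j\|n .
\]

\begin{proposition}[Rich integers have smoothly distributed divisors]\label{prop:smooth}
If $(\psi,\chi)$ is oscillating, then
\[
\sum_{m\ne0\ \mathrm{rich}}\nu(m)\Delta^*_{\psi,\chi}(m)\ll L^{-1/2000}.
\]
\end{proposition}

We first treat the primes below $v$.

\begin{lemma}[An $L^1$ estimate]\label{lem:L1}
If $(\psi,\chi)$ is oscillating and $n$ is a random element of $\CS_{<v}$, then $\E\int_\R|\Delta_{\psi,\chi}(n;u)|\dee u\ll L^{0.92}$.
\end{lemma}

\begin{proof}
The integrand is supported on an interval of length $O(\log2n)$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the square of the expectation is
\[
\ll\E\big[\tau(n)^{1/2}\log2n\big]\int_\R|\widehat\psi(t/2\pi)|^2\,\E\Big[\tau(n)^{-1/2}\Big|\sum_{d|n}\chi(d)d^{it}\Big|^2\Big]\dee t .
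\]
The first factor is $O((\log v)^{\sqrt2})$ by Mertens' estimates. The inner expectation is
\[
\ll\frac1{\log v}\prod_{p<v}\Big(1+\frac{|1+\chi(p)p^{it}|^2}{\sqrt2\,p}\Big)\ll(\log v)^{\sqrt2-1}\exp\Big(\sqrt2\,\mathrm{Re}\sum_{p<v}\frac{\chi(p)}{p^{1-it}}\Big).
\]
Standard bounds for Dirichlet $L$-functions show that the exponential is $\ll(2+|t|)^{\sqrt2}$ if $\chi$ is non-principal, and $\ll(|t|+|t|^{-1})^{\sqrt2}$ otherwise. In the latter case $\widehat\psi(0)=0$, so the integral over $t$ converges in both cases. We obtain the bound $O((\log v)^{\sqrt2-1/2})$, and $\sqrt2-1/2<0.92$.
\end{proof}

Next, we show that adding the large primes hardly increases the supremum of a function with small $L^1$ norm. We detect rich integers using
\[
\vartheta(n)\coloneqq\min\big\{1,(3/2)^{\Omega^*(n)-3\Lambda/2}\big\}.
\]

\begin{lemma}[Adding the large primes]\label{lem:large}
Let $G\colon\R\to[0,\infty)$ be integrable, with $G(u+t)\le e^{|t|}G(u)$ for all $u,t$. Put $G_n(u)\coloneqq\sum_{d|n}G(u-\log d)$. If $n$ is a random element of $\CS_{[v,X)}$, then
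\[
\E\big[\vartheta(n)\|G_n\|_\infty\big]\ll L^{-1/1500}\big(\|G\|_\infty+L^{-0.92}\|G\|_1\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\|G\|_\infty+L^{-0.92}\|G\|_1=1$. Since $\|G_n\|_\infty\le\tau(n)$ and $\E\tau(n)^2\ll e^{3\Lambda}=L^{0.03}$, the integers with $\tau(n)>L^{0.05}$ contribute $O(L^{-0.02})$.

Let $r\coloneqq10^4$, $M_j(n)\coloneqq\int G_n^j$ and $M_*\coloneqq M_1+M_r$. For $p\nmid n$, we have $G_{np}(u)=G_n(u)+G_n(u-\log p)$, whence
\[
M_*(np)=2M_*(n)+\sum_{0<j<r}\binom rj\int_\R G_n(u)^{r-j}G_n(u-\log p)^j\dee u .
\]
The function $G_n$ also satisfies $G_n(u+t)\le e^{|t|}G_n(u)$. This implies that $\|G_n\|_\infty^r\ll M_r(n)$. Together with Chebyshev's bound, it also implies that
\[
\sum_{p\ge v}\frac{G_n(u-\log p)^j}p\ll\frac{M_j(n)}{\log v}.
\]
By H\"older's inequality, $M_jM_{r-j}\le M_1M_{r-1}\le M_1M_*$. If $\tau(n)\le L^{0.05}$, then $M_1(n)\le L^{0.97}=o(\log v)$, and so
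\[
\sum_{v\le p<X,\ p\nmid n}\frac{M_*(np)}p\le(2\Lambda+1)M_*(n).
\]
Let $\Sigma_j$ be the sum of $M_*(n)/n$ over the $n\in\CS_{[v,X)}$ with exactly $j$ prime factors. We have shown that $j\Sigma_j\le(2\Lambda+1)\Sigma_{j-1}$ as long as $2^j\le L^{0.05}$. Since $\Sigma_0\le2L^{0.92}$, it follows that
\[
\E\big[\|G_n\|_\infty^r1_{\tau(n)\le L^{0.05}}\big]\ll e^{2\Lambda}L^{0.92}\le L .
\]
Finally, $\E\vartheta(n)\ll e^{\Lambda/2}(3/2)^{-3\Lambda/2}\le L^{-1/1000}$. As $\vartheta\le1$, H\"older's inequality bounds the remaining contribution by $O(L^{1/r-(1-1/r)/1000})$, which is acceptable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
The function $H\coloneqq\vartheta\Delta^*_{\psi,\chi}$ is admissible, and $\vartheta=1$ on rich integers. By \eqref{eq:transfer}, it suffices to bound $\langle H\rangle\asymp\E H(n_1n_2)$, where $n_1\in\CS_{<v}$ and $n_2\in\CS_{[v,X)}$ are independent random elements. Given $n_1$, put
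\[
G(u)\coloneqq\sup_{t\in\R}|\Delta_{\psi,\chi}(n_1;t)|e^{-|u-t|}.
\]
Then $H(n_1n_2)\le2\vartheta(n_2)\|G_{n_2}\|_\infty$ and $\|G\|_\infty\ll\Delta(n_1)$. On a unit interval, a smooth function $g$ is bounded by $\int(|g|+|g'|)$. Hence
\[
\|G\|_1\ll\int_\R\big(|\Delta_{\psi,\chi}(n_1;u)|+|\Delta_{\psi',\chi}(n_1;u)|\big)\dee u .
\]
The pair $(\psi',\chi)$ is oscillating as well. Lemmas \ref{lem:L1} and \ref{lem:large}, together with \eqref{eq:KTlog}, now give $\langle H\rangle\ll L^{-1/1500}L_2^{11/4}$.
\end{proof}

\section{The key fourth moment estimate}

For $D\ge1$ and a set $\CD$ of integers in $(D,2D]$, define a measure $\rho_\CD$ on the non-zero rationals by
\[
\int g\dee\rho_\CD\coloneqq\frac1D\sum_{d\in\CD}\sum_{a\ne0}g(a/d).
\]
We write $\rho_D$ when $\CD$ consists of all the integers in $(D,2D]$. If $t\ne0$ has denominator $q$ in lowest terms, then
\begin{equation}\label{eq:masses}
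\rho_\CD(\{t\})\le2/q,\qquad\text{and}\qquad\rho_Q(\{t\})\ge1/(2q)\quad\text{for all }Q\ge q .
\end{equation}
Put $\CE\coloneqq L_2^{-6/5}$ if $k=\ell$, and $\CE\coloneqq L_2^{-2/5}$ if $k<\ell$.

\begin{proposition}[Key estimate]\label{prop:key}
If $D\le Z^3X^{1/2}$ and $(1+D^2/X)\,\#\CD\ll X^{1/2}/Z$, then
\[
\int_{|t|\le T}|f_1f_2f_3f_4|\dee\rho_\CD\ll\CE .
\]
\end{proposition}

We need three lemmas, in which $\mu$ is a fixed Diophantine number. We say that a function $w$ on $[1,Y]$ has \emph{sieve density at most $\gamma$} if $|w|\le1$ and there are real numbers $|\xi_r|\le1$ such that
\[
|w(y)|\le\xi(y)\coloneqq\sum_{r|y,\ r\le M^2}\xi_r\qquad\text{and}\qquad\sum_{y\le Y}\xi(y)\le\gamma Y .
\]
Every $w$ with $|w|\le1$ has sieve density at most $1$. Suppose in addition that $Y\ge X^{1/7}$, that $2\le U<U'\le M$, and that each $y$ in the support of $w$ either has no prime factor in $(U,U']$ or is divisible by the square of such a prime. Adding $\sum_{U<p\le U'}1_{p^2|y}$ to an upper bound sieve of level $U'^2$, we see that $w$ has sieve density
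\begin{equation}\label{eq:density}
\ll\frac{\log U}{\log U'}+\frac1U .
\end{equation}

\begin{lemma}[The bound supplied by $\Delta$]\label{lem:prune}
Let $j\in\{k,\ell\}$, $P_j/M\le Y\le P_j$ and $1\le T'\le M^5/\delta$. Let $g(t)\coloneqq Y^{-1}\sum_{y\le Y}w(y)e(\mu ty^j)$, where $w$ has sieve density at most $\gamma\ll1$. Then
\[
\int_{|t|\le T'}|g|^4\dee\rho_\CD\ll\frac{T'\,\#\CD}{Y^2}+\gamma^4L_2^{11/4}+X^{-c}.
\]
\end{lemma}

\begin{proof}
Choose a kernel $K_0$ with $\widehat{K_0}\ge1_{[-1,1]}$. Insert the weight $\widehat{K_0}(t/T')$, add the terms with $a=0$, expand the fourth power and apply Poisson summation in $a$. This bounds the integral by
\[
\frac2{Y^4}\sum_{y_1,\dots,y_4\le Y}\prod_{i=1}^4|w(y_i)|\sum_{m\in\Z}T'K_0\big(T'(\mu(y_1^j+y_2^j-y_3^j-y_4^j)-m)\big)\,\#\{d\in\CD:d|m\}.
\]
For $m=0$, we use $|w|\le1$ and argue as in \eqref{eq:nu0} to obtain $O(T'\#\CD/Y^2)$. For $m\ne0$, we replace $|w|$ by $\xi$ and the last factor by $\Delta(m)$. Expanding $\xi$ and using Lemma \ref{lem:small}, we find that the resulting weight on $m$ satisfies the hypothesis of Lemma \ref{lem:transfer} with $W\ll\gamma^4$; the error term is $O(M^{12}X^{-1/70})$. The claim follows from \eqref{eq:KTlog}.
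\end{proof}

\begin{lemma}[Dilation]\label{lem:dilation}
Let $P\coloneqq P_k$ and $f(t)\coloneqq P^{-1}\sum_{y\in I}e(\mu ty^k)$, where $I\subseteq(0,P]$ is an interval. Let $2\le U<U'\le M$ and $J\ge1$. Let $\CA$ be a set of non-zero integers, each with at most $J$ distinct prime factors in $(U,U']$. Then
\[
\frac1D\sum_{d\in\CD}\sum_{\substack{a\in\CA\\|a|\le Td}}|f(a/d)|^4\ll\frac{U'^7\,T\,\#\CD}{P^2}+L_2^{11/4}\bigg(\frac{J(\log U)^4}U+\Big(\frac{\log U}{\log U'}\Big)^4\bigg).
\]
\end{lemma}

\begin{proof}
Denote the left-hand side by $\|f\|^4$, and let $\omega_0(y)$ count the distinct prime factors of $y$ in $(U,U']$. We have
\[
1_I(y)=\sum_{\substack{y=py'\\U<p\le U'}}\frac{1_I(py')}{1+\omega_0(y')}+w_0(y),
\]
where $0\le w_0\le1$ and $w_0$ is supported as required for \eqref{eq:density}. The contribution of $w_0$ is acceptable by Lemma \ref{lem:prune}.

Split the other terms into ranges $W<p\le2W$, with $W\in\{U,2U,4U,\dots\}$ and $W<U'$. For each $y'$, the condition $py'\in I$ confines $p$ to a subinterval of $(W,2W]$. The Fourier series of such an interval is $O(\min\{W,\|\theta\|^{-1}\})$, uniformly in $y'$. We may thus separate the variables at the cost of a factor $O(\log W)$ in the norm. We are left with functions
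\[
f_W(t)=\frac1W\sum_{W<p\le\min\{2W,U'\}}b_p\,g(p^kt),\qquad g(t)=\frac WP\sum_{y\le P/W}w(y)e(\mu ty^k),
\]
where $|b_p|\le1$ and $|w|\le1$, and $g$ does not depend on $p$.

By H\"older's inequality, $|f_W(a/d)|^4\ll W^{-1}\sum_p|g(p^ka/d)|^4$. An integer of the form $p^ka$ with $a\in\CA$ has at most $J+1$ prime factors in $(U,U']$, so it has $O(\min\{J,W\})$ such representations. Lemma \ref{lem:prune} with $T'=(2W)^kT$ and $Y=P/W$ therefore gives
\[
\|f_W\|^4\ll\frac{\min\{J,W\}}W\int_{|t|\le T'}|g|^4\dee\rho_\CD\ll\frac{W^{k+2}\,T\,\#\CD}{P^2}+\frac JWL_2^{11/4}.
\]
We conclude by summing over $W$ with Minkowski's inequality, recalling that $k\le4$.
\end{proof}

When $U$ is small, Lemma \ref{lem:dilation} misses a very sparse set of numerators. The next lemma handles sparse sets of frequencies.

\begin{lemma}[Sparse sets of frequencies]\label{lem:sparse}
Let $P\coloneqq P_k$ and $f(t)\coloneqq P^{-1}\sum_{y\in\CY}e(\mu ty^k)$, where $\CY$ is a set of integers in $[1,P]$. Let $\CF\subset[-T,T]$ be a set of rationals with denominators at most $Q$.
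\begin{itemize}
\item[(i)] We have $\sum_{t\in\CF}|f(t)|^4\ll(X+Q^2)TP^{-4}\big((\#\CY)^2+P^{13/7}\big)$.
\item[(ii)] Let $4\le U<U'\le X^{1/100}$. If every $y\in\CY$ has a prime factor in $(U,U']$ and $\#\CF\le TX/U'^8$, then $\sum_{t\in\CF}|f(t)|^4\ll(X+Q^2)TP^{-2}U^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $y\le P$, the average of $e(sy^k)$ over $|s|\le1/(4X)$ lies in $[2/\pi,1]$. Hence $Pf(t)$ is the average of $g(\mu t+s)$ over these $s$, where $g(\theta)=\sum_{y\in\CY}w(y)e(\theta y^k)$ and $1\le w\le\pi/2$. The arcs $\mu t+[-1/(4X),1/(4X)]$ with $t\in\CF$ cover each point of $\R/\Z$ at most $O(T(1+Q^2/X))$ times. Consequently,
\[
\sum_{t\in\CF}|f(t)|^4\ll\frac{(X+Q^2)T}{P^4}\int_0^1\omega|g|^4
\]
for a function $\omega\colon\R/\Z\to[0,1]$ with $\int\omega\le\#\CF/(TX)$. Part (i) now follows from Lemma \ref{lem:paucity}.

For (ii), assign to each $y\in\CY$ one of its prime factors $p\in(U,U']$. This splits $g$ as $\sum_pg_p$. Let $g_p^*$ be the part of $g$ with $p|y$, and put $h_p\coloneqq g-g_p^*$. At each point, either $|g|\le2|g_p^*|$ for some $p$, or $|g|\le2|h_p|$ for all $p$. Also, $|g|^2\ll U^{-1/4}\sum_pp^{5/4}|g_p|^2$ by the Cauchy--Schwarz inequality. Therefore
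\begin{equation}\label{eq:pointwise}
|g|^4\ll\sum_p|g_p^*|^4+U^{-1/4}\sum_pp^{5/4}|g_p|^2|h_p|^2 .
\end{equation}
By Lemma \ref{lem:paucity}, the first sum has integral $O(P^2/U)$.

Let $A_p$ be the average of $\omega|h_p|^2$ over the shifts by multiples of $p^{-k}$. Since $\omega\le1$, we have $0\le A_p\le O(P)+B_p$, where
\[
B_p(\theta)\coloneqq\sum_{\substack{y_1,y_2\in\CY,\ y_1\ne y_2\\p\nmid y_1y_2,\ p^k|y_1^k-y_2^k}}w(y_1)w(y_2)e\big(\theta(y_1^k-y_2^k)\big).
\]
Given $y_1$, the variable $y_2$ lies in at most $k$ classes modulo $p^k$. Lemma \ref{lem:paucity} thus gives
\[
\|B_p\|_2^2\ll P^2/p^k+P^{13/7}\ll P^2/p^3 .
\]
Furthermore, $\|A_p\|_1\le\|\omega\|_2\|h_p\|_4^2\ll P/U'^4$. From $\|A_p\|_2^2\ll P\|A_p\|_1+\|A_p\|_2\|B_p\|_2$, we infer that $\|A_p\|_2\ll Pp^{-3/2}$. The function $g_p$ has period $p^{-k}$, and so
\[
\int_0^1\omega|g_p|^2|h_p|^2=\int_0^1|g_p|^2A_p\le\|g_p\|_4^2\|A_p\|_2\ll P^2p^{-5/2}.
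\]
Inserting this in \eqref{eq:pointwise} gives $\int\omega|g|^4\ll P^2U^{-1/2}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
All integrals below are restricted to $|t|\le T$, and $q$ denotes the denominator of $t$ in lowest terms.

\medskip

{\it The case $k=\ell$.} Here $T/P_k^2\asymp X^{-1/2}$. By H\"older's inequality, it suffices to show that $\int|f|^4\dee\rho_\CD\ll L_2^{-5/4}L_3^4$ for each $f=f_i$. Put $U_0\coloneqq\exp(L_2^2)$ and $Q\coloneqq X^{1/2}/U_0^8$. We distinguish three types of pairs $(a,d)$.

Suppose first that $a/d$ has denominator $q\le Q$. By \eqref{eq:masses}, we may replace $\rho_\CD$ by $4\rho_Q$. We apply Lemma \ref{lem:dilation} with $(U,U',J)=(L^2,U_0,L)$, which allows all the numerators that occur. The contribution is $O(L_2^{-5/4})$.

Next, suppose that $a$ has at most $L_2^4$ distinct prime factors in $(L_2^{10},Z^{1/8}]$. Lemma \ref{lem:dilation} with $(U,U',J)=(L_2^{10},Z^{1/8},L_2^4)$ bounds the contribution by
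\[
O\big(Z^{-1/8}+L_2^{11/4}(L_3/L_2)^4\big).
\]

Let $\CF$ be the set of fractions arising from the remaining pairs. With $J=\lceil L_2^4\rceil$, we have
\[
\#\CF\ll\frac{TD^2}{J!}\Big(\sum_{p\le Z}\frac1p\Big)^J\ll TX\exp(-L_2^4),
\]
and each element of $\CF$ has mass at most $2/Q$. Write $f=f'+f''$, where $f'$ collects the $y$ having a prime factor in $(U_0^{20},\exp(L_2^3)]$. By Lemma \ref{lem:sparse}(ii), the contribution of $f'$ is
\[
\ll Q^{-1}Z^6X\cdot TP_k^{-2}\cdot U_0^{-10}\ll Z^6/U_0^2 .
\]
By Lemma \ref{lem:prune} and \eqref{eq:density}, that of $f''$ is $O(1/Z+L_2^{-5/4})$. This settles the case $k=\ell$.

\medskip

{\it The case $k=3<\ell$.} Now $f_1,f_2$ are cubic and $f_3,f_4$ have degree $\ell$. Put $Q_0\coloneqq\delta P_\ell^2$. Then $Q_0\le X^{1/2-c}$ and $XT/P_3^2\asymp Q_0$. Lemma \ref{lem:prune} and \eqref{eq:masses} give
\begin{equation}\label{eq:fl}
\int_{q\le Q}|f_i|^4\dee\rho_\CD\ll Q/Q_0\qquad(i=3,4;\ Q\ge LQ_0).
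\end{equation}
We apply H\"older's inequality separately in three ranges of $q$.

For $q\le LQ_0$, we use \eqref{eq:masses} and Lemma \ref{lem:dilation} with $(U,U',J)=(L^4,M,L)$. The fourth moments of $f_1$ and $f_2$ over this range are
\[
\ll M^7L(P_\ell/P_3)^2+L_2^7/L^2\ll L^{-3/2}.
\]
By \eqref{eq:fl}, the range contributes $O(L^{-1/4})$.

For $q>(X/Z)^{1/2}$, Lemma \ref{lem:sparse}(i) and \eqref{eq:masses} show that the fourth moments of $f_1$ and $f_2$ are $\ll(Z/X)^{1/2}(1+D^2/X)Q_0$. Those of $f_3$ and $f_4$ are $\ll\#\CD/Q_0+L_2^3$, by Lemma \ref{lem:prune}. In view of our hypotheses, the range contributes $O(Z^{-1/4})$.

Cover the remaining $q$ by blocks $X^{1/2}e^{-2Y}<q\le X^{1/2}e^{-Y}$, where $Y=2^{j-1}\log Z\le L/2$ with $j\ge0$. The fractions in one block form a set $\CF$ with $\#\CF\ll TXe^{-2Y}$. For $i=1,2$, split $f_i$ according to whether $y$ has a prime factor in $(Y^4,e^{Y/100}]$. By the sieve, only $O(P_3Y^{-1}\log Y)$ integers $y\le P_3$ have none. The two parts of Lemma \ref{lem:sparse} thus give
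\[
\sum_{t\in\CF}|f_i(t)|^4\ll Q_0\Big(\frac{\log Y}Y\Big)^2 .
\]
By \eqref{eq:masses} and \eqref{eq:fl}, a dyadic range of $q>LQ_0$ contributes $\ll\prod_{i=1}^2\big(Q_0^{-1}\sum_t|f_i(t)|^4\big)^{1/4}$, where $t$ runs over that range. A block contains $O(Y)$ dyadic ranges. By H\"older's inequality, it contributes $\ll Y^{1/2}\cdot Y^{-1}\log Y$. Summing over $Y$ gives $O(L_2^{-1/2}L_3)$, which completes the proof.
\end{proof}

\section{Closing the argument}

Put $D_1\coloneqq X^{1/2}/Z$.

\begin{corollary}[Only rich integers matter]\label{cor:rich}
For $D_1\ll D\ll X^{1/2}$, we have
\[
\sum_{m\ne0\ \mathrm{not\ rich}}\nu(m)\,\#\{d|m:D<d\le2D\}\ll\CE L_3 .
\]
\end{corollary}

\begin{proof}
By \eqref{eq:transfer} and \eqref{eq:KTlog}, the terms with $|m|\le X/L_2^{16}$ contribute $O(L_2^{-5/4})$. We may thus assume that $X/L_2^{16}<|m|\ll X$. If $|m|=dd'$ is not rich, then $d$ or $d'$ is poor. These factors lie in $O(L_3)$ intervals $(D',2D']$ with $X^{1/3}\le D'\le Z^3X^{1/2}$. Let $\CD$ be the set of poor integers in one such interval. The standard upper bound for sums of multiplicative functions (for instance \cite{shiu}) gives
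\[
\#\CD\le(4/3)^{3\Lambda/4}\sum_{d\le2D'}(3/4)^{\Omega^*(d)}\ll D'(4/3)^{3\Lambda/4}e^{-\Lambda/4}\le D'L^{-1/3000}.
\]
Since $Z^{10}\le L^{1/3000}$, Proposition \ref{prop:key} applies to $\CD$. By \eqref{eq:poisson}, we obtain
\[
\sum_{d\in\CD}\sum_{d|m}\nu(m)\ll L^{-1/3000}+\CE .\qedhere
\]
\end{proof}

For $d\ge1$, the congruence $m\equiv d^2\mod{2d}$ holds precisely when $m=x_1^2-x_2^2$ for integers $x_1,x_2$ with $x_1+x_2=d$. These integers are then unique.

\begin{corollary}[Differences of squares]\label{cor:asymp}
Fix $\phi\in C_c^\infty(\R)$. For $D_1\le D\le X^{1/2}$, we have
\[
S(D)\coloneqq\sum_{m\ne0}\nu(m)\sum_{\substack{d\ge1\\m\equiv d^2\mod{2d}}}\phi\Big(\log\frac dD\Big)=\frac V2\int_\R\phi+O(L_2^{-1/3}).
\]
\end{corollary}

\begin{proof}
When $D=D_1$, we may include $m=0$ at a cost of $O(1/Z)$, by \eqref{eq:nu0}. The claim then follows from \eqref{eq:poisson} and Proposition \ref{prop:key}.

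In general, we compare $S(D)$ with $S(D_1)$. By Corollary \ref{cor:rich}, we may restrict both sums to rich $m$. If $2^j\|m$, then the integers $d$ that occur are the numbers $2^id'$, where $d'$ is any odd divisor of $m$ and $i$ runs over a subset of $\{0,\dots,j\}$ depending only on $j$. Moreover,
\[
\phi\Big(\log\frac dD\Big)-\phi\Big(\log\frac d{D_1}\Big)=-\int_{\log D_1}^{\log D}\phi'(\log d-u)\dee u .
\]
Hence the two inner sums differ by $O(L_2\Delta^*_{\phi',\chi_0}(m))$, where $\chi_0$ is the principal character. Proposition \ref{prop:smooth} completes the proof.
\end{proof}

The pairs with $x_1=x_2$ have to be treated separately.

\begin{lemma}[Equal squares]\label{lem:equal}
Under the hypotheses of Theorem \ref{thm:pair}, and for fixed $B$, the inequality
\[
|\alpha(y_1^k-y_2^k)+\beta(z_1^\ell-z_2^\ell)|\le B
\]
has $o(P_kP_\ell)$ solutions with $y_1,y_2\le P_k$, $z_1,z_2\le P_\ell$ and $(y_1,z_1)\ne(y_2,z_2)$.
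\end{lemma}

\begin{proof}
There are $O(P_k)$ solutions with $y_1=y_2$ or $z_1=z_2$. If $k<\ell$, the divisor bound shows that there are at most $P_\ell^2X^{o(1)}$ others. So let $k=\ell$ and $P\coloneqq P_k$. For $n\ne0$, let $r(n)$ count the pairs $y_1,y_2\le P$ with $y_1^k-y_2^k=n$, and put $r(0)\coloneqq0$. We must show that the sum of $r(n)r(n')$ over $|n-\beta n'/\alpha|\le B/\alpha$ is $o(P^2)$.

A prime $p\equiv1\mod k$ divides $y_1^k-y_2^k$ for a proportion of pairs between $2/p$ and $4/p$. Fix $\eps>0$, and take a finite set of such primes whose reciprocals have a sufficiently large sum $A$. Let $\CN$ be the periodic set of integers divisible by at least $3A/2$ of them. By Chebyshev's inequality, $\CN$ has density at most $\eps$, and $\sum_{n\notin\CN}r(n)\le\eps P^2$ for large $P$.

Let $\CN'$ be the set of $n'$ such that $\beta n'/\alpha$ is within $B/\alpha$ of $\CN$. Since $\beta/\alpha$ is irrational, Weyl's equidistribution theorem gives $\sum_{n'\in\CN'}r(n')\ll\eps P^2$ for large $P$. Every solution has $n\notin\CN$ or $n'\in\CN'$. Also, $\sum_n(r(n)^2-r(n))\ll P^{13/7}$ by Lemma \ref{lem:paucity}. The Cauchy--Schwarz inequality now bounds the number of solutions by $O(\eps^{1/2}P^2)$.
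\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Take $F(\by)=\alpha(y_2^k-y_1^k)+\beta(y_4^\ell-y_3^\ell)$, and put
\[
E=x_1^2+\alpha y_1^k+\beta y_3^\ell,\qquad E'=x_2^2+\alpha y_2^k+\beta y_4^\ell .
\]
With $m=x_1^2-x_2^2$, we have $E'-E=F(\by)-m$. For each choice of integers with $x_1\ne x_2$, $x_1+x_2>0$ and $1\le y_i\le P_{k_i}$, place a mass $X^{-\sigma}$ at the point
\[
(t,\boldsymbol\eta,s)=\Big(\frac{x_1+x_2}{X^{1/2}},\ \Big(\frac{y_i}{P_{k_i}}\Big)_{1\le i\le4},\ \frac{E'-E}\delta\Big).
\]
Note that $\delta(P_kP_\ell)^2=X^\sigma$. Corollary \ref{cor:asymp} with $D=X^{1/2}$ holds for all $\phi$, all boxes and all kernels. It therefore shows that these measures converge vaguely on $(0,\infty)\times[0,1]^4\times\R$ to $\dee t\dee\boldsymbol\eta\dee s/(2t)$.

We next check that, for $x_1,x_2\ge1$ and bounded $s$, no mass escapes to $t=0$. Consider a dyadic range $t^2\asymp\eps$. In it, we have $0<|m|\ll\eps X$.
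\begin{itemize}
\item Let $\eps\ge L_2^{-16}$, and put $\eps'\coloneqq\max\{\eps,L_2^{-1/20}\}$. We apply Corollary \ref{cor:asymp} to each of the $\eps'$-boxes in \eqref{eq:boxes}. The mass is $O(\eps'^{1/4}+L_2^{1/5-1/3})$, and there are $O(L_3)$ such ranges.
\item For $L^{-8}\le\eps<L_2^{-16}$, the mass is $O(\eps^{1/4}L_2^{11/4})$, by \eqref{eq:transfer} with $H=\Delta$.
\item The ranges with $\eps<L^{-8}$ have total mass $O(1/L)$, by \eqref{eq:transfer} with $H=\tau$.
\end{itemize}
For fixed $t_0>0$, the region $t\le t_0$ thus has mass $O(t_0^{1/2})+o(1)$.

Now put $w_0\coloneqq\frac12\min\{\alpha,\beta\}$ and restrict to $x_1,x_2\ge1$ and $w\coloneqq E/X\in(w_0/2,w_0]$. For bounded $s$, the conditions $y_i\le P_{k_i}$ are then automatic. In the limit, the quantities $\xi_i=x_i/X^{1/2}$ satisfy
\[
t=\xi_1+\xi_2,\qquad w=\xi_1^2+\alpha\eta_1^k+\beta\eta_3^\ell=\xi_2^2+\alpha\eta_2^k+\beta\eta_4^\ell .
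\]
For fixed $\boldsymbol\eta$, this gives $\dee t/(2t)=\dee w/(4\xi_1\xi_2)$. Integrating over $\boldsymbol\eta$, we find that $(w,s)$ has the limiting distribution $(\kappa\sigma w^{\sigma-1})^2\dee w\dee s$. Since $\delta=X^{1-\sigma}$, we also have
\[
\kappa E'^\sigma-\kappa E^\sigma=(\kappa\sigma w^{\sigma-1}+o(1))s .
\]
By Lemma \ref{lem:equal}, distinct triples with $x_1=x_2$ give only $o(X^\sigma)$ further pairs. The number of pairs $i\ne j$ with $w_0X/2<E_i\le w_0X$ and $\lambda_j-\lambda_i\in I$ is therefore
\[
|I|X^\sigma\int_{w_0/2}^{w_0}\kappa\sigma w^{\sigma-1}\dee w+o(X^\sigma).
\]
The theorem follows on summing over dyadic values of $X$.
\end{proof}

\section{Proof of Theorem \ref{thm:gaps}}

Take $k=\ell=4$, so that $\delta=1$ and $\CE=L_2^{-6/5}$. Let $F(\by)=N-\sum_i\theta_iy_i^4$ and $X=2N/\min_i\theta_i$. Let $r_2(m)$ be the number of representations of $m$ as a sum of two squares. It suffices to show that, for every kernel and for the full box,
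\begin{equation}\label{eq:goal}
\sum_{m\ge0}r_2(m)\nu(m)=\pi\widehat K(0)\,\frac{\operatorname{vol}\{\by\in(0,\infty)^4:F(\by)>0\}}X+o(1),
\end{equation}
because the volume equals $\Gamma(5/4)^4(\theta_1\theta_2\theta_3\theta_4)^{-1/4}N$.

The term $m=0$ is negligible by \eqref{eq:nu0}. Fix $\eps>0$ and split the full box into $\eps$-boxes. The function $r_2/4$ is admissible, with $\langle r_2/4\rangle\ll1$. By \eqref{eq:boxes} and \eqref{eq:transfer}, the boxes meeting $\{|F|\le\eps X\}$ contribute $O(\eps^{1/4})$. Those on which $F<-\eps X$ are negligible. It remains to show that
\begin{equation}\label{eq:goal2}
\sum_{m\ge1}r_2(m)\nu(m)=\pi V+o(1)
\end{equation}
for a box on which $F>\eps X$. Here we may assume that $m\asymp_\eps X$.

For fixed $j_0$, the multiples of $2^{j_0}$ contribute $O(2^{-j_0})+o(1)$. This follows from Lemma \ref{lem:transfer} with $w(m)=\nu(2^{j_0}m)$, since $r_2(2m)=r_2(m)$. Every other sum of two squares satisfies $m\equiv2^j\mod s$, where $s\coloneqq2^{j+2}$, for exactly one $j<j_0$. Fix such a $j$.

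Let $\chi$ be the non-principal character modulo $4$. Choose a smooth non-increasing function $\Phi$ with $\Phi(u)+\Phi(-u)=1$ and $\Phi(u)=0$ for $u\ge1$. For $m\equiv2^j\mod s$, pairing each odd divisor $d$ with $2^{-j}m/d$ gives
\[
r_2(m)=8\sum_{d|m}\chi(d)\Phi\Big(\log\frac d{(2^{-j}m)^{1/2}}\Big)
=8\sum_{d|m}\chi(d)\Phi\Big(\log\frac d{D_1}\Big)-8\int_{\log D_1}^{\frac12\log(2^{-j}m)}\Delta_{\Phi',\chi}(m;u)\dee u .
\]
The range of integration lies in a fixed interval of length $O(L_2)$. By Proposition \ref{prop:smooth} and Corollary \ref{cor:rich}, the integral contributes
\[
\ll L_2\big(L^{-1/2000}+\CE L_3\big)=o(1).
\]

For the other term, we sum first over $m$ and apply \eqref{eq:poisson} to the modulus $sd$. Consider a frequency $t$ with denominator $q$, and let $q'$ be the odd part of $q$. It occurs precisely when $q|sq'$ and $q'|d$. The residue $b$ satisfies $b\equiv0\mod d$ and $b\equiv2^j\mod s$, so the phase $e(-tb)$ does not depend on $d$. After summing over $d$, the coefficient of $\widehat K(t)\prod_if_i(t)$ thus has absolute value at most
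\[
\frac8s\bigg|\sum_{q'|d}\frac{\chi(d)}d\Phi\Big(\log\frac d{D_1}\Big)\bigg|\ll\frac1q ,
\]
and it vanishes unless $q\le3sD_1$. By \eqref{eq:masses} and Proposition \ref{prop:key}, the non-zero frequencies contribute $O_j(\CE)$. The zero frequency contributes $(8/s)(\pi/4)V+o(1)=2^{-j-1}\pi V+o(1)$.

Summing over $j<j_0$ and letting $j_0\to\infty$ proves \eqref{eq:goal2}. Letting $\eps\to0$ then proves \eqref{eq:goal}, and with it Theorem \ref{thm:gaps}. \qed

\end{document}
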